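\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
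\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[The matrix Bochner problem without orthogonality]{The matrix Bochner problem without orthogonality: operators and recurrences of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Matrix Bochner Problem is the positive definite, three-term case of the discrete--continuous bispectral problem: find the matrix differential operators that have a sequence of eigenfunctions satisfying a recurrence of finite length. We solve this larger problem for irreducible operators, for every size, every differential order and every length of the recurrence. We assume neither a weight nor fullness, and the eigenfunctions need not be polynomials.

Every bispectral operator has a block triangular form in which each diagonal block either satisfies a polynomial equation or is a Darboux transformation of matrix polynomials in scalar operators from three explicit families, of Hermite--Laguerre, Jacobi and Hahn type. Conversely, all nondegenerate Darboux transformations of this kind are bispectral.
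\end{abstract}

\maketitle

\section{Introduction}

Bochner \cite{B29} determined the sequences of polynomials that are eigenfunctions of a second-order differential operator. Dur\'an \cite{D97} raised the corresponding question for matrix orthogonal polynomials, now called the Matrix Bochner Problem. Casper and Yakimov \cite{CY} answered it for weights $W$ whose algebra $\cD(W)$ of eigenoperators is full and contains a suitably positive operator of order two. These weights are Darboux transformations of direct sums of classical weights. Bono Parisi and Pacharoni \cite{BP} then found solutions of every size $N\geq 2$ that are not of this form. Their examples raise the question of what the building blocks of a general solution are.

Orthogonal polynomials satisfy a three-term recurrence. The aim of this paper is to show that a recurrence, of any length, is enough to determine the building blocks. Our operators act on the left on column vectors, which is the transpose of the convention in \cite{BP,CY}.

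\begin{definition}\label{def-bisp}
An $N\times N$ differential operator $D$ with meromorphic coefficients is \emph{bispectral} if, on some disc, there are a nonconstant scalar meromorphic function $\Theta$ and $N\times N'$ meromorphic matrices $\Psi_n$, $n\in\ZZ$, such that
\begin{equation}\label{bisp}
D\Psi_n=\Psi_n\Lambda_n,\qquad \Theta(x)\Psi_n=\sum_{|j|\le d}\Psi_{n+j}\,C_j(n).
\end{equation}
Here $\Lambda_n$ and $C_j(n)$ are constant matrices, $d$ does not depend on $n$, and the columns of all the $\Psi_n(x)$ together span $\CC^N$ for generic $x$.
\end{definition}

Some of the $\Psi_n$ may vanish. Thus the definition covers every operator in every algebra $\cD(W)$. It also covers quasi-definite, $d$-orthogonal and exceptional matrix polynomials, whenever they satisfy \eqref{bisp}.

This is the discrete--continuous version of the problem of Duistermaat and Gr\"unbaum \cite{DG}. For $N=1$ it was studied by Reach \cite{Re}. Gr\"unbaum and Haine \cite{GH} solved it when both operators have order two, and Haine and Iliev \cite{HI} solved it in rank one. Further examples are in \cite{GY,Ho}. For scalar polynomials and $\Theta=x$, the problem posed in \cite{HST} was recently solved by Castillo and Shapiro \cite{CS} for three-term recurrences, and by Castillo \cite{Ca} for longer ones. The matrix version goes back to Gr\"unbaum and Iliev \cite{GI}, and matrix examples with longer recurrences appear in \cite{BGZ}. To our knowledge, no general classification has been published, even for $N=1$.

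We now describe the building blocks. For a nonzero polynomial $p$, let $B_p$ be the algebra generated by the scalar operators
\[
u=y,\qquad h=y\partial_y,\qquad v=y^{-1}p(h).
\]
The derivations $\ad u$ and $\ad v$ of $B_p$ are locally nilpotent. A \emph{word} $\sigma$ is a finite product of automorphisms $e^{\ad q(u)}$ and $e^{\ad q(v)}$, with an arbitrary polynomial $q$ in each factor. The same word acts on every $B_p$. For a monic quartic $p=h^4+c_1h^3+c_2h^2+\cdots$ we put
\[
T_p=u+v-2h^2-(c_1+2)h-c_2-\tfrac14(c_1+1)(3-c_1)\in B_p .
\]

\begin{definition}\label{def-basic}
The \emph{basic operators} $L$ and their \emph{companions} $L^+$ are the following, where $\sigma$ is any word.
\begin{enumerate}
\item[(I)] \emph{Hermite--Laguerre type:} $L=L^+=\sigma(h)$, with $p$ arbitrary.
\item[(II)] \emph{Jacobi type:} $L=h^2-v$ and $L^+=(h+\frac12)^2-v$, with $\deg p\le 2$.
\item[(III)] \emph{Hahn type:} $L=\sigma(T_p)$ and $L^+=\sigma(T_{p^+})$, with $p=hp_1(h)$, $p^+=(h+1)p_1(h)$ and $p_1$ a monic cubic.
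\end{enumerate}
\end{definition}

\begin{remark}
A single factor $e^{\ad q(v)}$ in (I) gives the operators $h+vq'(v)$ of \cite{Ho}, among them those of Hermite and Laguerre. Type (II) contains the Jacobi and Bessel operators, up to affine changes and conjugation by a function. Types (I) and (III) contain operators of arbitrarily high order.
\end{remark}

Two $k\times k$ operators $E,E'$ with coefficients in $\CC(y)$ are \emph{Darboux equivalent} if $E\fU=\fU E'$ and $\fV E=E'\fV$ for some $k\times k$ operators $\fU,\fV$ with coefficients in $\CC(y)$ that are not zero divisors. If no $E'-c$, $c\in\CC$, is a zero divisor, Lemma \ref{lattice} shows that one can arrange $g(E')=\fV\fU$ and $g(E)=\fU\fV$ for a polynomial $g$. This is the usual exchange of factors. We call $E$ \emph{algebraic} if $g(E)=0$ for a nonzero polynomial $g$. Our main result is the following.

\begin{thm}\label{main}
\begin{enumerate}
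\item[i)] Let $D$ be bispectral. On a smaller disc, conjugation by an invertible matrix function makes $D$ block triangular, so that every diagonal block $E$ which is not algebraic has the following form. There is a local coordinate $y$ such that $\Theta$ is a Laurent polynomial in $y$, the coefficients of $E$ are rational in $y$, and $E$ is Darboux equivalent to
\begin{equation}\label{model}
\Phi(L)\oplus\Phi^+(L^+).
\end{equation}
Here $L$ is a basic operator, $\Phi$ and $\Phi^+$ are square matrix polynomials, and the second summand may be absent.
\item[ii)] Conversely, if $\Phi$ and $\Phi^+$ have no constant eigenvalue, then every operator Darboux equivalent to \eqref{model} is bispectral, with $\Theta$ a polynomial in $y$.
\end{enumerate}
\end{thm}

Algebraic blocks must be set aside, since $D=I$ is an eigenoperator of every sequence. Call $D$ \emph{irreducible} if no conjugation on any disc makes it block triangular with more than one block. An algebraic operator has an infinite-dimensional eigenspace, and so does an operator equivalent to \eqref{model} when $\Phi$ or $\Phi^+$ has a constant eigenvalue. Hence we obtain an exact criterion.

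\begin{cor}\label{cor-iff}
Let $D$ be irreducible, with finite-dimensional eigenspaces. Then $D$ is bispectral if and only if, after a change of variable and conjugation by a matrix function, it is Darboux equivalent to an operator \eqref{model}. In particular, up to these changes, the scalar bispectral operators of positive order are exactly the Darboux transformations of nonconstant polynomials in a basic operator.
\end{cor}

For polynomials, the proof also identifies the conjugating function.

\begin{cor}\label{cor-pol}
Let $P_n$, $n\geq 0$, be $N\times N$ matrix polynomials of degree $n$ with nonsingular leading coefficients, satisfying \eqref{bisp} with $\Theta=x$. Then $\CC(x)^N$ has a flag of $D$-stable subspaces in which every successive quotient where $D$ is not algebraic is isomorphic to $\cM^k$, with
\[
\cM=\sum_{j\ge0}\CC(y)\,\varphi^{(j)}(y)
\]
for an eigenfunction $\varphi$ of a basic operator $L$ or of $L^+$. On $\cM^k$, the variable $x$ acts as a Laurent polynomial in $y$, and $D$ acts as an operator Darboux equivalent to \eqref{model}.
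\end{cor}

Two questions are not treated here. We do not classify the off-diagonal blocks of reducible operators. Nor do we determine which Darboux transformations produce polynomials of every degree, or a positive weight.

Part ii) is proved in Section \ref{sec-basic} by the factorization method of \cite{BHY1}. The use of automorphisms to construct bispectral operators comes from \cite{BHY2,Ho}.

Most of the paper is devoted to part i). As in \cite{CY}, we study the noncommutative algebra generated by the two operators. In Section \ref{sec-red} we consider an eigenfunction with transcendental eigenvalue, and the field automorphisms that preserve the module it generates. They act on a parameter $s$ either by $s\mapsto s+j$ or by $s\mapsto\pm s+j$, with $j\in\ZZ$. Galois descent then turns $s$ or $s^2$ into a scalar differential operator. This step takes the place of the fullness hypothesis.

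In Section \ref{sec-sol} we identify this scalar operator. We compare an algebra attached to it, a Galois order in the sense of \cite{FO}, with a noncommutative Kleinian singularity of type $A$ or $D$ (see \cite{BJ,Le}). Then we apply Dixmier's method of weighted symbols \cite{Di}. Related uses of that method are in \cite{BJ,BW,CS}.

\section{Preliminaries}

\subsection{Differential operators and their fractions}
Let $K$ be a finite extension of $\CC(x)$. The ring $\cD_K=K[\partial]$ is a simple domain whose one-sided ideals are principal. Its skew field of fractions $Q$ embeds in $K((\partial^{-1}))$. So orders and leading coefficients are defined on $Q$, and they are invariant under conjugation. We use three standard facts.

\begin{enumerate}
\item[(D1)] If $X\in K\setminus\CC$, the centralizer of $X$ in $Q$ is $K$, and the elements of $Q$ killed by a power of $\ad X$ form $\cD_K$. Indeed, $\ad X$ lowers any nonzero order by exactly one.
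\item[(D2)] A finitely generated torsion $\cD_K$-module has an endomorphism algebra of finite dimension over $\CC$.
\item[(D3)] Let $\cA$ be an algebra of matrix differential operators containing $x$, and let $r$ belong to the algebra generated by $\cA$ and $\CC(x)$. Then $fr,rf\in\cA$ for some nonzero $f\in\CC[x]$. Indeed, $(\ad f)^na=0$ gives $f^na\in\cA f$ and $af^n\in f\cA$.
\end{enumerate}

For $F=\sum c_{ij}\lambda^i\mu^j$ write $F(\alpha,\beta)\cdot a=\sum c_{ij}\alpha^ia\beta^j$. We say that $a$ is \emph{$\alpha$-finite} if $F(\alpha,\alpha)\cdot a=0$ for some $F\ne0$. Such relations are the ad-conditions of \cite{DG,Re,BGZ}.

Suppose that the nonzero polynomials in $\alpha$ are invertible. Then factors of $F$ involving only one variable can be dropped, and $a$ is $\alpha$-finite exactly when $\CC(\alpha)a\CC(\alpha)$ has finite dimension as a right $\CC(\alpha)$-space. Hence the $\alpha$-finite elements form an algebra. This algebra is the same for $\alpha$ and $\alpha'$ if $\CC(\alpha)$ and $\CC(\alpha')$ lie in a commutative subalgebra that is finite-dimensional over both.

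\begin{lemma}\label{lattice}
\begin{enumerate}
\item[(a)] Let $R$ be a domain whose one-sided ideals are principal, and let $B$ be a subring of $\Frac R$. Suppose that the right module $BwR$ is finitely generated for some $w\neq0$. This holds if $g_1Bg_2\subset R$ with $g_1g_2\ne0$. Then $B$ is conjugate to a subring of $R$.
\item[(b)] Let $E,E'$ be square matrices over $\cD_K$, and let $a$ be a matrix over $Q$ with $F(E,E')\cdot a=0$. If $F$ is monic in $\lambda$, then $g(E)a$ has entries in $\cD_K$ for some polynomial $g\ne0$. If $F$ is monic in $\mu$, the same holds for $ag(E')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $BwR=w'R$ for some $w'\neq 0$, so $w'^{-1}Bw'\subset R$.

(b) The columns of the matrices $E^ia$, together with $\cD_K^k$, generate a finitely generated right module stable under $E$. Apply (D2) to its quotient by $\cD_K^k$. The second assertion is symmetric.
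\end{proof}

A simple Artinian ring $\cQ$ is the \emph{ring of fractions} of a subring $\cA$ if, for any finitely many $q_i\in\cQ$, there are $b,c\in\cA$, invertible in $\cQ$, with $bq_i,q_ic\in\cA$. The next lemma is a form of the Faith--Utumi theorem \cite{FU}.

\begin{lemma}\label{FU}
Let $\cQ$ be the ring of fractions of $\cA$.
\begin{enumerate}
\item[(a)] If $0\ne q\in\cQ$, then $\cQ q\cA=\cA q\cQ=\cQ$.
\item[(b)] If $\eta$ is a primitive idempotent, every element of the skew field $\eta\cQ\eta$ has the form $a_1a_2^{-1}$ with $a_1,a_2\in\cA\cap\eta\cQ\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The left ideal $J=\cQ q\cA$ satisfies $Jc=J$ for invertible $c\in\cA$, by comparing lengths. So it is two-sided. The other equality is symmetric.

(b) Given $q\in\eta\cQ\eta$, take invertible $b,c\in\cA$ with $b\eta,\eta c,qc\in\cA$. By (a), $a_2=\eta cab\eta\ne0$ for some $a\in\cA$. Both $a_2$ and $qa_2$ lie in $\cA$.
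\end{proof}

\subsection{Difference operators}\label{sec-diff}
Let $S$ be the shift, $Sr(s)=r(s+1)S$. The letter $\cR$ denotes one of two algebras, each with a distinguished element $t=t(s)$:
\begin{align*}
\text{cyclic case:}\quad&\cR=\CC(s)[S^{\pm1}],&&t=s;\\
\text{dihedral case:}\quad&\cR=\Big\{\sum r_jS^j\in\CC(s)[S^{\pm1}]: r_{-j}(s)=r_j(-s)\Big\},&&t=s^2.
\end{align*}
The elements involving only shifts with $|j|\le d$ form a $\CC(t)$-space $\cR_{\le d}$ of dimension $2d+1$. Put $F_0=\lambda-\mu$, and for $j>0$ define $F_j$ by
\[
F_j(\lambda,t(z))=(\lambda-t(z+j))(\lambda-t(z-j)).
\]
Thus $F_j=(\lambda-\mu)^2-j^2$ in the cyclic case, and $F_j=(\lambda-\mu)^2-2j^2(\lambda+\mu)+j^4$ in the dihedral case. The notation $F_{1/2}$ always refers to the dihedral case. For integers $j\geq1$,
\begin{equation}\label{Fj}
F_j(t,t)\cdot(r_jS^j+r_{-j}S^{-j})=0,\qquad\text{so}\qquad (F_0F_1\cdots F_d)(t,t)\cdot\cR_{\le d}=0 .
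\end{equation}

For real $a$, let $\deg_a$ be the degree for which $s$ has degree $1$ and $S$ has degree $a$. The \emph{symbol} of an operator is its part of top degree, with the coefficients expanded at $s=\infty$ and $S$ replaced by a commuting variable $\zeta$. Degrees and symbols extend to fractions and are invariant under conjugation. In degree $\deg_a X+\deg_a b-1$, the commutator $[X,b]$ is given by the bracket
\[
\{f,g\}=\zeta(f_\zeta g_s-f_sg_\zeta)
\]
of the symbols. Therefore, if a power of $\ad X$ kills $b$ and $\xi$ is the symbol of $X$, then a power of $\{\xi,\cdot\}$ kills the symbol of $b$.

\section{Fundamental properties of the basic operators}\label{sec-basic}

The algebra $B_p$ has the basis formed by the monomials $h^iu^j$ and $h^iv^j$, and the defining relations
\[
[h,u]=u,\qquad [h,v]=-v,\qquad uv=p(h),\qquad vu=p(h+1).
\]
It embeds in the cyclic algebra $\cR$ by $h=s$, $u=S^{-1}$, $v=p(s+1)S$. We shall use the \emph{translation} $(u,v,h)\mapsto(u,v,h+b)$ onto $B_{p(h+b)}$, and the \emph{swap} $(u,v,h)\mapsto(v,u,-h)$ onto $B_{p(1-h)}$. Both isomorphisms take words to words. By substitution, both take $T_p$ to the operator $T$ of the new quartic.

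In the dihedral algebra, let $\widehat B_p$ be generated by $t$ and
\[
Y=\frac{p(s)}{2s(2s+1)}(S-1)+\frac{p(-s)}{2s(2s-1)}(S^{-1}-1).
\]
On an even function $f$ we have
\begin{equation}\label{Yf}
Yf=\frac{f_1(s)-f_1(-s)}{2s},\qquad f_1(s)=p(s)\frac{f(s+1)-f(s)}{2s+1}.
\end{equation}
So $Y$ creates no poles, and $\widehat B_p$ acts on $\CC[t]$. This action is faithful, by interpolation.

\begin{prop}\label{lowrank}
\begin{enumerate}
\item[(a)] If $\deg p\le2$ and $\kappa$ is the coefficient of $s^2$ in $p$, then $Y+\kappa\mapsto u$, $t\mapsto h^2-v$ defines an embedding $\widehat B_p\to B_{p(-h)}$.
\item[(b)] If $p=(s+a)(s+b)(s+c)$, then $Y\mapsto h$, $t\mapsto T_{\tilde p}$ defines an isomorphism $\widehat B_p\to B_{\tilde p}$, where
\[
\tilde p(h)=h(h+a+b-1)(h+a+c-1)(h+b+c-1).
\]
\end{enumerate}
\end{prop}

\begin{proof}
(a) Put $\phi_k=\Gamma(k+s)\Gamma(k-s)$, with $k$ in a coset of $\ZZ$ on which $p$ has no zeros. From \eqref{Yf},
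\[
t\phi_k=k^2\phi_k-\phi_{k+1},\qquad (Y+\kappa)\phi_k=p(k-1)\phi_{k-1}.
\]
The algebra $\widehat B_p$ acts faithfully on the span of the $\phi_k$, which contains $\phi_k\CC[t]$. So does $B_{p(-h)}$, by $h\phi_k=-k\phi_k$, $u\phi_k=p(k-1)\phi_{k-1}$ and $v\phi_k=\phi_{k+1}$.

(b) The continuous dual Hahn polynomials $q_n$, normalized to be monic in $t$, satisfy $Yq_n=nq_n$ and
\[
tq_n=q_{n+1}-\big(2n^2+(2a+2b+2c-1)n+ab+ac+bc\big)q_n+\tilde p(n)q_{n-1};
\]
see \cite[\S9.3]{KLS}. These identities are polynomial in $a,b,c$. The map $q_n\mapsto y^n$ turns $Y$ into $h$ and $t$ into $T_{\tilde p}$. These two elements generate $B_{\tilde p}$, because $[h,T_{\tilde p}]=u-v$.
\end{proof}

Up to translation, every monic quartic occurs in (b). Consequently, for every basic $L$ the algebra generated by $y$ and $L$ embeds in $\cR$ with $L\mapsto t$, and the same holds for $L^+$. The algebra $\cR$ is cyclic in type (I) and dihedral otherwise. Also, $L$ and $L^+$ have positive order, since their adjoint actions on the algebras $B_p$ containing them are not locally nilpotent.

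\begin{prop}\label{companion}
In types \textup{(II)} and \textup{(III)} there are nonzero $a,a'\in\CC(y)[\partial_y]$ such that
\[
F_{1/2}(L^+,L)\cdot a=0,\qquad F_{1/2}(L,L^+)\cdot a'=0.
\]
\end{prop}

\begin{proof}
In type (II) take $a=1$ and $a'=y-\kappa$, where $\kappa$ is the coefficient of $h^2$ in $p$. In type (III) with $\sigma=1$ take $a=1$ and $a'=h+1$. The four identities follow by substitution from the relations of $B_p$. In type (III) it is convenient to put $w=y^{-1}p_1(h)$, so that
\[
v=wh,\qquad v^+=w(h+1),\qquad T_{p^+}-T_p=w-h-\tfrac12c_1-\tfrac14 .
\]

For general $\sigma$, consider the algebra of $2\times2$ operators generated by $uI$, $hI$, $\operatorname{diag}(v,v^+)$, $E_{21}$ and $(h+1)E_{12}$. We have $v^+-v=w$, $v^+w=wv$ and $v(h+1)=(h+1)v^+$. Hence both $\ad uI$ and $\ad\operatorname{diag}(v,v^+)$ are locally nilpotent on this algebra. So $\sigma$ acts on it as an automorphism preserving matrix positions. Apply it to the two identities for $\sigma=1$.
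\end{proof}

\begin{proof}[Proof of Theorem \ref{main} \textup{ii)}]
In type (I) we absorb $\Phi^+$ into $\Phi$. Let $k_0,k_1$ be the sizes of $\Phi,\Phi^+$. Write $E'$ for \eqref{model} and put $\mathbf L=LI_{k_0}\oplus L^+I_{k_1}$. On a small disc consider the solution spaces
\[
W_z=\ker(L-t(z))^{\oplus k_0}\oplus\ker\big(L^+-t(z+\tfrac12)\big)^{\oplus k_1},\qquad 2z\notin\ZZ .
\]
Let $\cF$ be the algebra generated by $y$, $\mathbf L$, the constant block diagonal matrices, and the operators $a,a'$ of Proposition \ref{companion} placed in the entries of the corresponding off-diagonal blocks. By \eqref{Fj} and that proposition, every element of $\cF$ is $\mathbf L$-finite and maps $W_z$ into $\sum_{|j|\le d}W_{z+j}$, with $d$ independent of $z$. Taking commutators with $y$, we see that $\cF$ and $\CC(y)$ generate all matrix operators with rational coefficients.

Suppose $E\fU=\fU E'$. By Lemma \ref{lattice}(b), some $g(E')\fU^{-1}$ is a differential operator. By (D3) there is a nonconstant $f\in\CC[y]$ with $b=g(E')\fU^{-1}f\fU\in\cF$.

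Since $\Phi$ and $\Phi^+$ have no constant eigenvalue, $g(E')$ divides a nonzero scalar polynomial $g_0(\mathbf L)$ in $\cF$. Let $F(\mathbf L,\mathbf L)\cdot b=0$, where $F$ has no factor in one variable. The resultant $g_1(\mu)$ of $F(\lambda,\mu)$ and $g_0(\lambda)$ is nonzero, and $bg_1(\mathbf L)\in g_0(\mathbf L)\cF$. Cancelling $g(E')$ gives
\[
f\,\fU\,g_1(\mathbf L)=\fU b'\qquad\text{with } b'\in\cF .
\]
Choose $z$ so that $g_1(\mathbf L)$ is invertible on every $W_{z+n}$. Let the columns of $\Psi_n$ be the images under $\fU$ of a basis of $W_{z+n}$. Then \eqref{bisp} holds for $E$ with $\Theta=f$.

If a row $r(y)$ annihilates all the $\Psi_n$, each entry of $r\fU$ has an infinite-dimensional kernel. Hence $r\fU=0$ and $r=0$. This proves the spanning condition.
\end{proof}

\section{Reduction to a scalar operator}\label{sec-red}

\subsection{Rational coefficients}
Let $D$ be bispectral. After shrinking the disc we take $\Theta$ as the coordinate $x$. Let $V_n$ be the span over $\CC$ of the columns of $\Psi_n$, and let $V=\sum V_n$. Let $\cA$ be the algebra generated by $x$ and $D$, and let $\cA'$ be generated by $\cA$ and $\CC(x)$. By (D3), $\CC(x)V$ is an $\cA'$-module.

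\begin{lemma}\label{adcond}
The space $\CC(x)V$ has finite dimension over $\CC(x)$. As an operator on this space, every $a\in\cA$ is $D$-finite.
\end{lemma}

\begin{proof}
Suppose that $r$ vectors in $\sum_{|j|\le n}V_j$ are independent over $\CC(x)$. Their products with $1,x,\dots,x^l$ are $r(l+1)$ independent vectors in a space of dimension at most $N'(2n+2dl+1)$. Hence $r\le2dN'$.

Next, $a$ maps each $V_n$ into $\sum_{|j|\le d'}V_{n+j}$ for some $d'$, and so do the $l^2$ operators $D^iaD^j$ with $0\le i,j<l$. These have order at most $Cl$, with $C$ independent of $l$. The jets of order $Cl$ of the vectors in $V$ span a space of dimension $O(l)$ over the meromorphic functions. So there are $O(l)$ columns such that an operator of order at most $Cl$ which kills them kills all of $V$. Each column imposes at most $(2d'+1)N'$ linear conditions on a combination $\sum c_{ij}D^iaD^j$. For large $l$ there is a nonzero solution. A differential operator that kills the $\CC[x]$-module $V$ also kills $\CC(x)V$.
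\end{proof}

Until the end of the proof of Proposition \ref{scalar} we fix a composition factor $U\cong\CC(x)^m$ of the $\cA'$-module $\CC(x)V$ on which $D$ is not algebraic. We replace $D$, $\cA$ and $\cA'$ by their images in $\End_\CC U$. These consist of differential operators with rational coefficients, since $\ad x$ is nilpotent on them. We also replace $V$ by the corresponding subquotient. Thus $V$ is an $\cA$-submodule which spans $U$, and it is the sum of the kernels in $V$ of the operators $(D-c)^{N'}$, $c\in\CC$.

Let $\Omega$ be an algebraic closure of $\CC(s)$. For $z\in\Omega\setminus\CC$ put $\cW_z=x^z\Omega((x^{-1}))$, and write $\ell$ for $\log x$. Every nonzero element of $\CC(x)[\partial]$ is bijective on $\cW_z$ and on $\cW_z[\ell]$, because its indicial polynomial at infinity does not vanish on $z+\ZZ$.

\begin{lemma}\label{formal}
\begin{enumerate}
\item[(a)] $D$ has infinitely many eigenvalues on $U$, and all but finitely many eigenspaces are finite-dimensional.
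\item[(b)] Let $\lambda\in\Omega\setminus\CC$. The kernel of $D-\lambda$ on $\cW_z[\ell]^m$ is finite-dimensional over $\Omega$, and it is zero except for finitely many $z$ modulo $\ZZ$. The generalized $\lambda$-eigenspace in $\cW_z^m$ is finite-dimensional.
\item[(c)] $D$ has an eigenvector in $\cW_s^m$ with eigenvalue in $\Omega\setminus\CC$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an indeterminate $\lambda$, the matrix $D-\lambda$ is not a zero divisor over the Noetherian domain $\CC(x)[\partial][\lambda]$. So a nonzero scalar operator $T(\lambda)$ in this domain is a left multiple of it. This gives the second assertion of (a). Let $\chi(z,\lambda)\neq0$ be the indicial polynomial of $T$ at infinity.

In (b), suppose $(D-\lambda)^l\psi=0$. The entries of $\sum_{i<l}\eps^i(D-\lambda)^{l-1-i}\psi$ are killed by $T(\lambda+\eps)$ modulo $\eps^l$. If such an entry has leading power $x^{z+j}$, its coefficient is killed by $\chi(z+j+\partial_\ell,\lambda+\eps)$. This forces $\chi(z+j,\lambda)=0$, which leaves finitely many values of $z+j$. For each of them the possible coefficients form a finite-dimensional space when $l=1$. In the absence of logarithms, the dimension is bounded for all $l$ by the multiplicity of $\lambda$ as a root of $\chi(z+j,\cdot)$. This proves (b).

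For every polynomial $g\ne0$ the operator $g(D)$ is nonzero, so $g(D)V$ contains vectors of arbitrarily large degree at infinity. Inductively we find distinct $\lambda_i\in\CC$ and vectors $\psi_i\in V$ of strictly increasing degrees $n_i$, with $(D-\lambda_i)^{N'}\psi_i=0$. This completes (a).

Write $\psi_i=x^{n_i}\sum_{j\ge0}c_{ij}x^{-j}$. In a nonprincipal ultrapower of $\CC$, the elements $s=(n_i)$ and $\lambda=(\lambda_i)$ are transcendental over $\CC$. The nonzero series $x^s\sum_j(c_{ij})_i\,x^{-j}$ is killed by $(D-\lambda)^{N'}$, so there is an eigenvector of the same kind. Then $\chi(s+j,\lambda)=0$ for some $j$, and $\lambda$ lies in the algebraic closure $\Omega$ of $\CC(s)$. Applying a suitable $\Omega$-linear functional to the coefficients gives (c).
\end{proof}

\begin{prop}\label{matrixring}
There are a finite extension $K$ of $\CC(x)$ and an isomorphism $\cA'\cong\Mat_k(\cD_K)$ which takes $x$ to $xI$.
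\end{prop}

\begin{proof}
The ring $\cA'$ is prime, since $U$ is a faithful simple module. For a $\CC(x)$-subspace $W\subset U$, consider the right ideal $J_W=\{r\in\cA':rU\subset W\}$. Choose $W$ minimal with $J_W\ne0$. Then $J_Ww=J_WU=W$ for all $w\neq0$ in $U$.

Let $R$ be the algebra of restrictions to $W$ of the elements of $\cA'$ that preserve $W$. If $0\ne b\in R$ commutes with $x$, then $0\ne bJ_W\subset J_{bW}$, so $bW=W$. Thus the centralizer $K$ of $x$ in $R$ is a division algebra of finite dimension over $\CC(x)$. By Tsen's theorem it is a field.

The derivation $\delta=[\,\cdot\,,x]$ is locally nilpotent. If it is nonzero on $R$, there is $\partial\in R$ with $\delta(\partial)=1$, and then $R=\cD_K$. Otherwise $R=K$. In both cases $R$ is simple, so the image of $J_W$ in $R$, a nonzero ideal, contains $1$. A preimage $e\in J_W$ of $1$ is an idempotent with $e\cA'e\cong R$.

If $R=K$, then $\cA'e$ is a minimal left ideal, hence isomorphic to $U$. So $\End_{\cA'}U\cong K$, and every eigenspace of $D$ is a vector space over $K$. This contradicts Lemma \ref{formal}(a). Hence $R=\cD_K$.

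On the left $R$-module $J_W$ we have $\delta(\partial r)=\partial\delta(r)+r$, so $J_W=\bigoplus_j\partial^j(J_W\cap\ker\delta)$. Therefore $e$ can be chosen in the centralizer $Z$ of $x$ in $\cA'$. The same argument gives $e\cA'=\cD_K\otimes_KeZ$ and $\cA'e=Ze\otimes_K\cD_K$.

Since $\cA'$ is prime, the pairing $eZ\times Ze\to K$ of finite-dimensional spaces is nondegenerate. Dual bases $a_i$, $b_i$ give matrix units $b_ia_j\in Z$ and an isomorphism $\cA'e\cA'\cong\Mat_k(\cD_K)$. A nonzero ideal of a prime ring that has an identity element is the whole ring.
\end{proof}

Put $Q=\Frac\cD_K$ and $\cQ=\Mat_k(Q)$. By (D3), $\cQ$ is the ring of fractions of $\cA$. Nonzero elements of $\cD_K$ act on $U$ as operators with invertible leading coefficient. Hence $\cQ\subset\Mat_m(\Frac\CC(x)[\partial])$, and $\cQ_\Omega=\cQ\otimes_\CC\Omega$ acts on $\cW_z[\ell]^m$.

Choose a polynomial $g\ne0$ for which the kernel of $g(D)$ on $Q^k$ is largest. Then $Q^k=\ker g(D)\oplus\operatorname{im}g(D)$. On the kernel, $D$ has a constant matrix $C$ in a Jordan basis. On the image, all nonzero polynomials in $D$ are invertible. Let $\pi\in\cQ$ be the projection onto the image.

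\subsection{Symmetries of a generic eigenfunction}
The ring $Q\otimes_\CC\Omega$ is a localization of the ring of differential operators on a smooth affine curve over $\Omega$. So it is Noetherian, and its finitely generated torsion modules have finite length. In particular $\cQ_\Omega/\cQ_\Omega(D-\lambda)$ has finite length for $\lambda\in\Omega\setminus\CC$.

Let $\psi$ be the eigenvector of Lemma \ref{formal}(c), and let $M$ be a simple submodule of $\cQ_\Omega\psi$. Let $\Sigma$ be the set of nonconstant eigenvalues of $D$ on $M$. Let $M^{\rm fin}\subset\pi M$ be the sum of the corresponding generalized eigenspaces.

\begin{lemma}\label{infinite}
The space $M^{\rm fin}$ is stable under $\pi\cA$, the set $\Sigma$ is infinite, and $\End M=\Omega$.
\end{lemma}

\begin{proof}
If $F(D,D)\cdot a=0$ and $(D-\lambda)^l\psi'=0$, then $F(D,\lambda)^la\psi'=0$. For nonconstant $\lambda$ the polynomial $F(\cdot,\lambda)$ is nonzero. This gives the first assertion.

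Clearing denominators, we see that $M$ meets $(\cA\otimes\Omega)\psi$ nontrivially. By Lemma \ref{FU}(a) we can write $1=\sum q_i\pi a_i$ with $q_i\in\cQ$ and $a_i\in\cA$. It follows that $M^{\rm fin}$ contains some $\psi'\ne0$. The independent vectors $x^j\psi'$ all lie in $\sum q_iM^{\rm fin}$. So $M^{\rm fin}$ has infinite dimension, and $\Sigma$ is infinite by Lemma \ref{formal}(b). Finally, the division algebra $\End M$ acts on a nonzero finite-dimensional eigenspace, so it equals $\Omega$.
\end{proof}

For $g\in\operatorname{Aut}(\Omega/\CC)$, let ${}^gM$ be the twist of $M$ by $g$. Put $G=\{g:{}^gM\cong M\}$.

\begin{prop}\label{galois}
After an affine change of $s$, the group $G$ consists of all automorphisms $g$ with $gs\in\Gamma s$, where $\Gamma$ is either the cyclic group $\{s\mapsto s+j\}$ or the dihedral group $\{s\mapsto\pm s+j\}$, $j\in\ZZ$.
\end{prop}

\begin{proof}
Fix $\lambda\in\Sigma$. For each $\mu\in\Sigma$ choose $g$ with $g\mu=\lambda$. Then ${}^gM$ is one of the finitely many simple quotients, up to isomorphism, of $\cQ_\Omega/\cQ_\Omega(D-\lambda)$. Hence $G$ has finitely many orbits on $\Sigma$, and one of them is infinite.

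The classes $z$ modulo $\ZZ$ for which $M$ embeds in $\cW_z^m$ form a finite $G$-stable set containing $s$. Let $G^0$ be the normal subgroup of finite index that fixes each of them. Then $g\mapsto gs-s$ is a homomorphism $G^0\to\ZZ$. Let $G^{00}$ be its kernel. Since $M$ is finitely presented, it is defined over a finite extension of $\CC(s)$. Therefore $G^{00}=\Gal(\Omega/\Omega_1)$ with $\Omega_1$ finite over $\CC(s)$.

All orbits of $G^{00}$ on $\Omega$ are finite, so $G^0\ne G^{00}$. An element of $G^0\setminus G^{00}$ normalizes $G^{00}$. It therefore acts on $\Omega_1$, lifting a nontrivial translation of $s$. The branch points of $\Omega_1/\CC(s)$ in $\CC$ form a finite set invariant under this translation, so there are none. Hence $\Omega_1=\CC(s)$.

The subgroup $G^{00}$ consists of the elements of $G^0$ all of whose orbits on $\Omega$ are finite, so it is normal in $G$. Thus $\Gamma=G/G^{00}$ is a group of M\"obius transformations of $s$. It has an infinite cyclic group of translations as a normal subgroup of finite index. Such a group has one of the two stated forms.
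\end{proof}

\subsection{Descent}
The absolutely simple module $M$ is isomorphic to all its twists under $\Gal(\Omega/\CC(s))$. The obstruction to descent lies in the Brauer group of $\CC(s)$, which is zero by Tsen's theorem. So $M=M_1\otimes_{\CC(s)}\Omega$ for a module $M_1$ over $\cQ\otimes\CC(s)$.

Take $\lambda\in\Sigma$, and put $\Omega_0=\CC(s,\lambda)$ and $n=[\Omega_0:\CC(\lambda)]$. Then $M_1\otimes_{\CC(s)}\Omega_0$ is a quotient of
\begin{equation}\label{cover}
M'=\cQ_{\Omega_0}/\cQ_{\Omega_0}(D-\lambda)\cong(\cQ\pi)^n,
\end{equation}
where $\lambda$ acts on $\cQ\pi$ by right multiplication by $D$. Thus $M_1$ has finite length over $\cQ$, and $\cH=\End_\cQ M_1$ is a simple Artinian ring containing $\CC(s)$. We let it act on the right.

Each element of $\Gamma$ lifts to a semilinear $\cQ$-automorphism of $M_1$, since $\Hom$ commutes with extension of scalars. The dihedral group is the free product of the groups generated by $\iota_0:s\mapsto-s$ and $\iota_1:s\mapsto1-s$. Their fixed fields are generated by $t_0=s^2$ and $t_1=(s-\frac12)^2$. The square of a lift of $\iota_i$ lies in $\CC(t_i)$, and every element of this field is a norm from $\CC(s)$. So the lifts can be taken to be involutions. In both cases we obtain a homomorphism from the skew group algebra $H=\CC(s)\rtimes\Gamma$ to $\cH$.

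In the dihedral case put $e_i=(1+\iota_i)/2$. In the cyclic case we use only $i=0$, with $e_0=1$ and $t_0=s$. Then $e_iHe_i\cong\cR$, with $t_ie_i$ corresponding to $t$.

\begin{lemma}\label{descent}
\begin{enumerate}
\item[(a)] $H$ maps isomorphically onto the algebra of $s$-finite elements of $\cH$.
\item[(b)] The idempotents $e_i$ are primitive, and $e_i\cH e_i=\Frac(e_iHe_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider left multiplication by $s$ on $\cH\otimes_{\CC(s)}\Omega=\Hom_\cQ(M_1,M)$. An eigenvector with eigenvalue $z$ is a nonzero map ${}^gM\to M$, where $gs=z$. So the eigenvalues form the orbit $\Gamma s$, and each eigenspace is a line spanned by an element of $\Gamma$. It remains to exclude Jordan chains of length two.

Multiplying such a chain by an element of $\Gamma$ gives $\nabla\in\cH$ with $s\nabla-\nabla s=1$. It extends to a $\cQ$-linear map of $M$ satisfying the Leibniz rule for $d/ds$. Let $M\subset\cW_z^m$. The derivation $d/ds$ also acts on $\cW_z[\ell]^m$, sending $x^z$ to $(dz/ds)\,\ell x^z$, and it commutes with $\cQ$. Hence $\phi\mapsto\frac{d}{ds}\circ\phi-\phi\circ\nabla$ acts on $\Hom_{\cQ_\Omega}(M,\cW_z[\ell]^m)$ and raises the degree in $\ell$ by one. But this space is finite-dimensional by Lemma \ref{formal}(b), since $M$ is generated by an eigenvector. This is a contradiction.

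(b) The module $M_1e_i$ is a quotient of \eqref{cover}, compatibly with $t_i$. A $\cQ$-complement to the kernel identifies $e_i\cH e_i$ with a corner $\eta\Mat_n(\cQ)\eta$. An element of this corner with entries in $\cA$ is a $\lambda$-finite endomorphism of $M'$, by Lemma \ref{adcond}, and hence is $t_i$-finite. It kills the kernel, so the endomorphism it induces on $M_1e_i$ is $t_i$-finite too. By (a), that endomorphism lies in $e_iHe_i$.

Now apply Lemma \ref{FU}(b) to $\Mat_n(\cA)$. For each primitive idempotent $e'\in e_i\cH e_i$, the skew field $e'\cH e'$ consists of quotients of elements of $e_iHe_i\cap e'\cH e'$. Since $e_iHe_i$ has no zero divisors, there cannot be two orthogonal such idempotents. So $e'=e_i$.
\end{proof}

We can now state the reduction to a scalar operator.

\begin{thm}\label{reduction}
There is an embedding $\cR\subset Q$ of the cyclic or the dihedral algebra with the following properties.
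\begin{enumerate}
\item[(a)] $Q=\Frac\cR$, and $\cR$ is the algebra of $t$-finite elements of $Q$.
\item[(b)] $D$ is conjugate in $\cQ$ to $\Phi_0(t)\oplus\Phi_1(t^+)\oplus C$. Here $\Phi_0,\Phi_1$ are matrix polynomials without constant eigenvalues, and $\Phi_0$ has positive size. The second summand occurs only in the dihedral case, and $t^+$ may be any element of $Q$ such that $F_{1/2}(t^+,t)\cdot a=0$ for some $0\ne a\in Q$.
\item[(c)] $t$ lies in $\cD_K$ and has positive order, and $\cR$ contains a nonconstant polynomial $X=f(x)$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{descent}, $M_1e_0$ is a simple $\cQ$-module. We identify it with $Q^k$, and $e_0\cH e_0$ with $Q$. This gives (a), with $\cR=e_0He_0$.

\emph{Step 1: the form of $D$.} The space $\cP=M^{\rm fin}\cap M_1$ is the torsion submodule of $\pi M_1$ over $\CC(s)[D]$. It is nonzero and stable under $\pi\cA$ and $H$. The group $\Gamma$ permutes its primary components. No nontrivial translation fixes a component, since the eigenvalues are nonconstant. So each stabilizer is trivial or conjugate to $\langle\iota_0\rangle$ or $\langle\iota_1\rangle$.

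Choose in each orbit one component whose stabilizer is trivial, $\langle\iota_0\rangle$ or $\langle\iota_1\rangle$. For a free dihedral orbit, add its image under $\iota_0$. Taking invariants under the relevant $\iota_i$ gives $D$-stable $\CC(t_i)$-spaces $\cV_i\subset\cP e_i$ with
\[
\cP=\bigoplus_i\cV_i\otimes_{\CC(t_i)}e_iH .
\]
Replacing $s$ by $\frac12-s$ if necessary, we may assume $\cV_0\neq0$.

The map $\cP e_0\otimes_\cR Q\to\pi Q^k$ is injective because $Q=\Frac\cR$. It is surjective because $\cA\phi Q=Q^k$ for every nonzero vector $\phi$, by Lemma \ref{FU}(a). Hence
\[
\pi Q^k=\bigoplus_i\cV_i\otimes_{\CC(t_i)}e_i\cH e_0 .
\]
Each $e_i\cH e_0$ is a line over $Q$, on which $t_i$ acts as an element $L_i\in Q$, with $L_0=t$. So $D$ is conjugate to $\bigoplus_i\Phi_i(L_i)\oplus C$, where $\Phi_i$ is the matrix of $D$ on $\cV_i$. Its entries are rational functions and its eigenvalues are nonconstant. Property (a) holds for $L_1$ as well, with its own copy of $\cR$.

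\emph{Step 2: the element $t^+$.} We have $\cH e_0=e_0Q\oplus t_1e_0Q$, and $F_{1/2}(\lambda,t_0)$ is the minimal polynomial of $t_1$ over $\CC(t_0)$. If $F_{1/2}(t^+,t)\cdot a=0$, the $Q$-linear map $e_0\mapsto a$, $t_1e_0\mapsto t^+a$ intertwines $t_1$ with $t^+$. It is nonzero on one of the two lines $e_1\cH e_0$ and $(s-\frac12)e_1\cH e_0$. On both, $t_1$ acts as $L_1$. So $t^+$ is conjugate to $L_1$.

\emph{Step 3: integrality.} Fix $i$ with $\cV_i\ne0$ and write $L=L_i$, $\Phi=\Phi_i$. We have $\Phi(L)^j=\fV D^j\fU$ for fixed rectangular matrices $\fU,\fV$ over $Q$. Let $w\neq0$ clear the denominators of $\fU$ on the right. As $f$ runs over the entries of all powers of $\Phi$, the elements $f(L)w$ lie in a finitely generated right $\cD_K$-module. So finitely many of them, say $f_j(L)w$, generate the others.

Since $\Phi$ is not algebraic, the pole orders of these entries are unbounded at some $c\in\CC\cup\{\infty\}$. For any such $c$, put $\tau=(L-c)^{-1}$ if $c$ is finite and $\tau=L$ otherwise. Choose an entry $f$ such that all $f_j/f$ vanish at $c$. Then $w\in\sum_j(f_j/f)(L)\,w\cD_K$. Clearing denominators, written as polynomials in $\tau^{-1}$ with constant term $1$, gives $w\in\sum_{j=1}^l\tau^{-j}w\cD_K$ for some $l$. Thus $\CC[\tau]w\cD_K$ is finitely generated. By Lemma \ref{lattice}(a), $\tau$ is conjugate to an element of $\cD_K$.

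If this element were in $K$, there would be $b\in Q$ with $[b,L]=1$. By (a) it would lie in $\cR$, which is impossible because $[b,t]$ has no term in $S^0$. So $\tau$ has positive order. If $c$ were finite, $L-c$ would have negative order. The top-order part of $F_j(t,t)\cdot(S^j+S^{-j})=0$ would then give $F_j(c,c)=0$ for all $j\ge1$, which is false.

Hence $c=\infty$. The powers of $\Phi$ have a common denominator, so $\Phi$ preserves a $\CC[t]$-lattice and is conjugate to a matrix polynomial. This proves (b). After conjugating $\cR$, we also have $t\in\cD_K$, of positive order.

\emph{Step 4: the function $X$.} By Lemma \ref{lattice}(b) there are rectangular matrices $\fU,\fV$ of full rank over $\cD_K$ with $D\fU=\fU\Phi_0(t)$ and $\fV D=\Phi_0(t)\fV$. By (D3), $\fU f\fV\in\cA$ for a nonconstant $f\in\CC[x]$. This element is $D$-finite, so $fI$ is $\Phi_0(t)$-finite. The algebra $\CC(t)[\Phi_0]$ is finite-dimensional over both $\CC(t)$ and $\CC(\Phi_0)$. Hence $f$ is $t$-finite, and it lies in $\cR$ by (a).
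\end{proof}

\section{Solutions of the bispectral problem}\label{sec-sol}

\subsection{Integral forms}
An \emph{integral form} of $\cR$ is a subalgebra $\cF\ni t$ such that $\CC(t)\cF=\cR$ and each $\cF\cap\cR_{\le d}$ is a finitely generated left $\CC[t]$-module. The algebras $B_p$ and $\widehat B_p$ are integral forms. Finite generation holds because they act faithfully on $\CC[t]$. For $\widehat B_p$, the elements $Y^j$ and $[t,Y^j]$ span $\cR$ over $\CC(t)$.

\begin{prop}\label{forms}
Let $\cF$ be an integral form. After applying an automorphism of $\cR$ that fixes $t$, there are a monic polynomial $p$ and $0\ne g\in\CC[t]$ such that
\[
g\cF g\subset B\qquad\text{and}\qquad gBg\subset\cF,
\]
where $B=B_p$ in the cyclic case and $B=\widehat B_p$ in the dihedral case. In the dihedral case, every $\sum_{|j|\le d}r_jS^j\in\cF$ with $d\ge1$ and $r_d\ne0$ satisfies
\begin{equation}\label{lower}
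\deg r_d\ge d(\deg p-2).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: localization.} The algebra $\cR$ acts on finitely supported families of Laurent series $f_z\in\CC((s-z))$, $z\in\CC$. In the dihedral case we require the family to be even. The space of these families is the direct sum of the fields $\CC((t-t(z)))$, one for each value $t(z)$. Let $a_{zw}$ be the block of $a\in\cR$ that goes from the summand at $w$ to the summand at $z$. Put $\cO_z=\CC[[t-t(z)]]$, and let $\cF_{zw}$ be the $\cO_z$-span of the blocks $a_{zw}$ with $a\in\cF$.

Right multiplication by $t$ on $\cO_z\otimes_{\CC[t]}(\cF\cap\cR_{\le d})$ has the distinct eigenvalues $t(s+j)$, $|j|\le d$. Hensel's lemma splits this module according to their values at $z$. Therefore $\cO_z\otimes\cF=\bigoplus_{t(w)}\cF_{zw}$. It follows that each $\cF_{zw}$ is a full $\cO_z$-lattice in the corresponding space of blocks, and is stable under $\cO_w$ on the right. It also follows that
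\[
\cF_{zw}\cF_{ww'}\subset\cF_{zw'},\qquad \cF=\{a\in\cR:a_{zw}\in\cF_{zw}\text{ for all }z,w\}.
\]

Use the local variable $\eps=s-z$ at each $z$. A nonzero polynomial multiple of $S+S^{-1}$ lies in $\cF$. Hence $1\in\cF_{z,z\pm1}$ for $z$ outside a finite set. So $\cF_{zw}$ does not change when $z$ or $w$ moves by one step outside this set.

\emph{Step 2: invariants.} For a coset $c\in\CC/\ZZ$, take $z\ll0\ll w$ in $c$. As $\sum r_jS^j$ runs over $\cF$, let $n_c^+$ be the least order of $r_{w-z}$ at $z$, and let $n_c^-$ be the least order of $r_{z-w}$ at $w$. These integers vanish for almost all $c$. In the dihedral case $n_c^-=n_{-c}^+$.

In the dihedral case we call the cosets $\ZZ$ and $\frac12+\ZZ$ \emph{special}. All other cosets, and all cosets in the cyclic case, are \emph{ordinary}.

For an ordinary coset, $a_{zw}$ is multiplication by $r_{w-z}(z+\eps)$. If $z,w$ are far out on the same side, $\cF_{zw}$ is both a ring and a lattice, so it equals $\CC[[\eps]]$. On opposite sides it equals $\eps^{n_c^\pm}\CC[[\eps]]$. In particular $n_c^++n_c^-\ge0$.

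For a special coset it is enough to take $z,w\gg0$. Then $a_{zw}=r_{w-z}+r_{-w-z}\,\iota$, where $\iota$ is the substitution $\eps\mapsto-\eps$. The lattice $\cF_{zw}$ is a ring, and it has a $\CC[[\eps]]$-basis $1$, $\xi=\eps^{n}\iota+b(\eps)$, with $n=n_c^+$. Since $\eps\xi+\xi\eps=2\eps b$ belongs to the ring, we may take $b=b_0/\eps$ with $b_0\in\CC$. Then $\xi^2=(-1)^n\eps^{2n}+b_0^2\eps^{-2}$ must be a power series. So either $n\ge0$ and $b_0=0$, or $n=-1$ and $b_0=\pm1$.

Suppose that two integral forms $\cF$ and $B$ have the same numbers $n_c^\pm$ and the same signs $b_0$. Then $\cF_{zw}=B_{zw}$ when both $z$ and $w$ lie outside some finite set. By Step 1, the remaining indices give only finitely many distinct pairs of lattices. So $g\cF g\subset B$ and $gBg\subset\cF$ as soon as $g$ vanishes to high enough order on that finite set.

\emph{Step 3: the standard forms.} Write $\ord_c r=\sum_{z\in c}\ord_zr$. For $B_p$ we have $n_c^+=\ord_cp$ and $n_c^-=0$. We claim that for $\widehat B_p$,
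\begin{equation}\label{inv}
n_c^+=\ord_cp\quad(c\text{ ordinary}),\qquad n_c^+=\ord_cp-1\quad(c\text{ special}),
\end{equation}
and that $b_0=-1$ whenever $n_c^+=-1$.

In any monomial in $t$ and $Y$, a term contributing to $S^j$, $j>0$, uses each of the steps from $i$ to $i+1$, $0\le i<j$. So its coefficient is $r_j=\tilde r\prod_{i=0}^{j-1}p(s+i)$, where $\tilde r$ depends polynomially on $p$ and has poles only in $\frac12\ZZ$. By \eqref{Yf}, the blocks of $\widehat B_p$ preserve power series. Applying a block to $1$ and to $\eps$ shows that $r_j$ has at most a simple pole at $z$, provided $z\neq0$ and $z+j\ne0$. The same follows for $\tilde r$ when $p$ is generic, and hence for all $p$.

This proves the inequalities $\geq$ in \eqref{inv}, and $Y^{w-z}$ gives equality. The operator $\eps^{-1}(\iota+b_0)$ preserves power series only for $b_0=-1$. The claim follows.

\emph{Step 4: normalization.} For rational $\rho\ne0$, the substitution $S\mapsto\rho(s)S$ is an automorphism of $\cR$, provided that $\rho(s)\rho(-s-1)=1$ in the dihedral case. It adds $\pm\ord_c\rho$ to $n_c^\pm$. In the cyclic case we use it to make every $n_c^-$ zero.

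In the dihedral case we take $\rho=q(s)/q(-s-1)$ to make $n_c^+\ge0$ for all ordinary $c$. Next, $\rho=-1$ changes the sign $b_0$ on $\frac12+\ZZ$ only, and $\rho=(s+1)/s$ changes both signs. Neither affects the numbers $n_c^+$. So we can make the signs equal to $-1$. In both cases $\cF$ now has the invariants of $B$ for a suitable monic $p$.

Finally, the $l$-th power of the element in \eqref{lower} has top coefficient $\prod_{i=0}^{l-1}r_d(s+id)$. Taking $z\ll0$ in $c$ and $l$ large gives $\sum_{i\in\ZZ}\ord_{z+id}r_d\ge n_c^+$. Summing over $d$ consecutive values of $z$ and over all $c$ gives \eqref{lower}.
\end{proof}

\subsection{Identification of the scalar operator}
We return to Theorem \ref{reduction}. The algebra $\cF=\cR\cap\cD_K$ is an integral form. Indeed, $\CC(t)\cF=\cR$ by \eqref{Fj} and Lemma \ref{lattice}(b). Moreover $\cD_K$ is a free left $\CC[t]$-module, because $t$ has positive order, so its submodules of finite rank are finitely generated.

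Let $B$ be given by Proposition \ref{forms}. We have $X\in\cF$, and $B$ is conjugate to a subring of $\cD_K$ by Lemma \ref{lattice}(a). Hence:
\begin{enumerate}
\item[(N1)] $g_1\CC[X]g_2\subset B$ for some nonzero $g_1,g_2\in\Frac B$;
\item[(N2)] some conjugate of $X$ is ad-nilpotent on every element of $B$.
\end{enumerate}
Both properties are preserved by automorphisms of $B$. The next lemma adapts the argument of \cite{Di} to elements that need not belong to $B$.

\begin{lemma}\label{dixmier}
Let $p$ be monic and let $0\neq X\in\Frac B_p$ satisfy \textup{(N1)} and \textup{(N2)}. Then there is a word $\sigma$ such that $\sigma(X)$, or its image under the swap, has order zero in $\partial_y$.
\end{lemma}

\begin{proof}
Put $r=\deg p$. In this proof $\deg_a$ gives degree $1$ to $h$ and degree $a$ to $u$, so that $\deg_av=r-a$. Then $\deg_0$ is the order, and $\deg_r$ is the order after the swap.

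The symbols of $B_p$ span the normal domain $\CC[u,v,h]/(uv-h^r)$. By (N1), the powers of the symbol $\xi$ of $X$ have a common denominator, so $\xi$ lies in this domain. By (N2), the derivation $\{\xi,\cdot\}$ is locally nilpotent on it. If $r=0$, this derivation kills the unit $u$. Taking $a=0$, we see that $X$ has order zero.

Let $r\ge1$, and write $u=\alpha^r$, $v=\beta^r$, $h=\alpha\beta$, with $\{\beta,\alpha\}=1/r$. A derivation of a domain of characteristic zero that is locally nilpotent on a subring, over which the domain is integral, is locally nilpotent \cite{Va}. So $\{\xi,\cdot\}$ is locally nilpotent on $\CC[\alpha,\beta]$. By Rentschler's theorem \cite{Rn}, the kernel of a nonzero locally nilpotent derivation of $\CC[\alpha,\beta]$ is generated by a coordinate. Thus $\xi$ is a polynomial in a coordinate.

By Lemma \ref{lattice}(a), $X$ is conjugate to an element of $\CC(h)[u^{\pm1}]$. So $a\mapsto\deg_aX$ is convex and piecewise linear, with finitely many pieces. Inside each piece $\xi$ is a monomial, hence a multiple of some $u^i$ or $v^j$, and the piece is $ia$ or $j(r-a)$. If all pieces are of the first kind then $\deg_0X=0$. If all are of the second kind then $\deg_rX=0$.

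Otherwise let $i,j\ge1$ be the largest exponents that occur, and choose $a\in(0,r)$ with $ia=j(r-a)$. The symbol $\xi$ contains both $u^i$ and $v^j$, and it is homogeneous for positive weights. So it is a power of a homogeneous coordinate, and such a coordinate has a nonzero linear term. Up to exchanging the roles of $u$ and $v$,
\[
\xi=c\,(\beta+c'\alpha^e)^{rj},\qquad cc'\ne0 .
\]
Since $\xi$ is a polynomial in $u,v,h$, we have $e=rl-1$ for an integer $l\ge1$, and $\deg_au^l=1$. The automorphisms $e^{\ad c''u^l}$ therefore preserve $\deg_a$. On symbols they fix $\alpha$ and add multiples of $\alpha^e$ to $\beta$. One of them turns $\xi$ into $cv^j$. This lowers $i$ without raising $j$, and we conclude by induction on $i+j$.
\end{proof}

\begin{prop}\label{scalar}
There are a basic operator $L$ and an isomorphism $\cD_K\to\CC(y)[\partial_y]$ which takes $K$ to $\CC(y)$, takes $x$ to a Laurent polynomial, and takes $t$ to a conjugate of $\pm L$ in the skew field of fractions. In the cyclic case $L$ has type \textup{(I)}. In the dihedral case $L$ has type \textup{(II)} or \textup{(III)}, and the sign is $+$.
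\end{prop}

\begin{proof}
We first find an isomorphism $\gamma:Q\to\Frac\CC(y)[\partial_y]$ such that $\gamma(t)=\pm L$, $\gamma(B)\subset\CC[y^{\pm1}][\partial_y]$, and $\gamma(X)$ has order zero. In the cyclic case this is Lemma \ref{dixmier}.

In the dihedral case put $n=\deg p$ and write $X=\sum_{|j|\le d}r_jS^j$ with $r_d\ne0$. Here $d\ge1$, since $X$ does not commute with $t$. We use the degrees of Section \ref{sec-diff}.

For generic $a>0$, the symbol of $X$ is a multiple of $s^e\zeta^j$ with $0\le j\le d$, and that of $Y$ is a multiple of $s^{n-2}\zeta$. Apply $\{s^e\zeta^j,\cdot\}$ repeatedly to $s^{n-2}\zeta$. At step $i+1$ the numerical factor is $j(n-2-i)-e$. By (N2) one of these factors vanishes, so $e\le j(n-2)$. With \eqref{lower} and continuity we obtain
\begin{equation}\label{squeeze}
d(n-2+a)\le\deg_aX\le d\max(0,n-2+a)\qquad\text{for all }a\ge0 .
\end{equation}

\emph{The case $n\ge4$ is impossible.} For $a=0$ the symbol of $X$ is $s^e\phi(\zeta)$, where $e=d(n-2)\ge2d$ and $\phi$ is a Laurent polynomial with extreme exponents $\pm d$. Let $\zeta_0\ne0$ be a root of $\phi$, of multiplicity $\nu$. Then $1\le\nu\le2d\le e$. The $i$-th iterated bracket of this symbol with $s^2$ is $s^{2+i(e-1)}\psi_i(\zeta)$, where $\psi_0=1$ and
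\[
\psi_{i+1}=\zeta\big((2+i(e-1))\phi'\psi_i-e\phi\psi_i'\big).
\]
By induction $\psi_i$ vanishes at $\zeta_0$ to order exactly $i(\nu-1)$, because the relevant coefficient is $2\nu+i(e-\nu)>0$. So no $\psi_i$ is zero, contrary to (N2).

\emph{The case $n=3$.} Apply Proposition \ref{lowrank}(b), then Lemma \ref{dixmier}, and then a translation. We obtain $\gamma$ with $L$ of type (III).

\emph{The case $n\le2$.} Let $\gamma$ extend the embedding in Proposition \ref{lowrank}(a). It is onto, because $[h^2-v,y]$ has order one. Take $a=2-n$. The element $Y+\kappa$, which corresponds to $y$, has degree zero and nonconstant symbol. So all nonzero elements of $\CC(y)$ have degree zero. Now $t$ has degree two and is a quadratic polynomial in $h$ over $\CC(y)$, so $h$ has degree one. Thus $\deg_a$ is the order in $\partial_y$, and $\gamma(X)$ has order zero by \eqref{squeeze}.

This constructs $\gamma$ in all cases. By (N1) and Lemma \ref{lattice}(a), $\gamma(X)$ is conjugate to a differential operator of order zero, that is, to some $\phi\in\CC(y)$. Taking leading coefficients in (N1) shows that the powers of $\phi$ have a common denominator over $\CC[y^{\pm1}]$. So $\phi$ is a Laurent polynomial.

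Compose $\gamma$ with this conjugation. By (D1), the new map takes $K$ onto $\CC(y)$ and $\cD_K$ onto $\CC(y)[\partial_y]$. The image of $x$ is integral over $\CC[\phi]$, so it is a Laurent polynomial too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} \textup{i)} and of Corollary \ref{cor-pol}]
By Propositions \ref{matrixring} and \ref{scalar}, the algebra $\cA'$ acting on $U$ is $\Mat_k(\CC(y)[\partial_y])$. Hence $U=\cM^k$ for a simple $\CC(y)[\partial_y]$-module $\cM$ of finite dimension over $\CC(y)$. Let $E$ be the matrix corresponding to $D$. By Theorem \ref{reduction}(b) and Proposition \ref{companion}, $E$ is conjugate over the skew field to $E'=\Phi(L)\oplus\Phi^+(L^+)\oplus C$.

Write $\fV E=E'\fV$ with $\fV$ invertible. By Lemma \ref{lattice}(b), the rows of $\fV$ belonging to $\Phi(L)\oplus\Phi^+(L^+)$ become differential after multiplication by a nonzero polynomial in that operator. The rows belonging to $C$ become differential after multiplication by a common left denominator. The columns of $\fV^{-1}$ are treated in the same way. So $E$ and $E'$ are Darboux equivalent, and we absorb $C$ into $\Phi$.

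By Lemma \ref{formal}(a), $E$ has infinitely many eigenvalues on $\cM^k$. So does $E'$, because the intertwiner has finite-dimensional kernel. Therefore $L$ or $L^+$ has an eigenvector in $\cM$, and this vector generates $\cM$. A local solution embeds the simple module $\cM$ in a field of meromorphic functions. For polynomials $P_n$ we have $\CC(x)V=\CC(x)^N$, so Corollary \ref{cor-pol} follows.

Finally, let $\cO$ be the field of meromorphic functions on a small disc. Choose the branches of $y$ as a function of $x$, and a horizontal basis of $\cM$ on each branch. Then $\cO\otimes_{\CC(x)}\cM^k$ becomes a direct sum of copies of $\cO^k$, with $D$ acting on each as $E$. No copy has a proper nonzero $D$-stable subspace, since $\cA'$ contains all constant $k\times k$ matrices.

Now return to the original space $V$, and do this for every factor of a composition series of $\CC(x)V$ on which $D$ is not algebraic. The map $\cO\otimes_{\CC(x)}\CC(x)V\to\cO^N$ is onto and commutes with $D$. The image of the resulting flag is a $D$-stable flag of $\cO^N$. On each nonzero quotient, $D$ is either algebraic or one of the operators $E$. A basis adapted to this flag gives the block triangular form.
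\end{proof}

\section{Explicit examples of size $2\times2$}

We close with three illustrations of Corollary \ref{cor-pol}.

\subsection{The singular solutions}
The operator attached in \cite{BP} to the weight
\[
W=T\operatorname{diag}(e^{-x^2+2bx},e^{-x^2})\,T^*,\qquad T=\begin{pmatrix}1&ax\\0&1\end{pmatrix},
\]
is conjugate by $T$ to a diagonal matrix of Hermite operators plus constants. So there are two blocks, each with $k=1$ and $\cM$ of dimension one. The other families of \cite{BP} split in the same way into $N$ blocks. This is consistent with their being singular: a Darboux transformation in the sense of \cite{CY} must match two sequences degree by degree, whereas multiplication by $T$ mixes degrees.

\subsection{An example of Hermite--Laguerre type}
Take $p=h$, so that $v=\partial_y$. Put $b=y-\partial_y^2+\partial_y$ and $b^*=\frac12(y-\partial_y^2-\partial_y)$. Then $[b,b^*]=1$, and $L=b^*b$ is the image of $h$ under a word with three factors.

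The function $\varphi=e^{y/2}\operatorname{Ai}(y+\frac14)$ satisfies $b\varphi=0$. Write $(b^*)^j\varphi=\alpha_j(y)\varphi+\beta_j(y)\varphi'$ and set
\[
P_n=\begin{pmatrix}\alpha_{2n}&\alpha_{2n+1}\\ \beta_{2n}&\beta_{2n+1}\end{pmatrix}.
\]
Since $y=(b^*-\frac12b)^2+b^*+\frac12b$, these polynomials have degree $n$ and nonsingular leading coefficients, and they satisfy a three-term recurrence. Moreover $DP_n=P_n\operatorname{diag}(2n,2n+1)$, where the fourth-order operator $D$ is obtained from $L$ by the substitution
\[
\partial_y\mapsto\partial_y+\begin{pmatrix}0&y\\1&1\end{pmatrix}.
\]
Here $k=1$ and $\cM$ has dimension two.

\subsection{An example of Hahn type}
Let $p=q_1q_2$ with $q_1,q_2$ generic monic quadratics. Let $\varphi\neq0$ solve the Bessel-type equation $q_1(h)\varphi=y\varphi$. For a polynomial $f$,
\[
uf(h)\varphi=q_1(h)f(h-1)\varphi,\qquad vf(h)\varphi=q_2(h+1)f(h+1)\varphi .
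\]
So $T_p$ acts on $f$, up to an additive constant, as the Hahn difference operator
\[
f\mapsto q_1(h)\big(f(h-1)-f(h)\big)+q_2(h+1)\big(f(h+1)-f(h)\big).
\]
Let $f_j$ be its monic eigenpolynomial of degree $j$. Write $f_j(h)\varphi=\alpha_j(y)\varphi+\beta_j(y)\,h\varphi$, and define $P_n$ as above.

Multiplication by $h$ is tridiagonal in the basis $f_j$, and $2u-T_p-[h,T_p]$ is a quadratic polynomial in $h$. Hence $y$ acts by a five-term recurrence, and the $P_n$ satisfy a three-term matrix recurrence. They are eigenfunctions of the fourth-order operator induced by $T_p$ on $\cM=\CC(y)\varphi\oplus\CC(y)h\varphi$.

\end{document}
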